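# SECTIONS OF SINGULAR FIBRATIONS OVER SURFACES: THE TSEN–LANG THEOREM AND THE OKA PRINCIPLE

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

In this paper we prove that a holomorphic family of hypersurfaces of degree $d$ in $\mathbb{CP}^m$ over a complex surface, with smooth general fiber and $m\ge d^2$, has a meromorphic section near every point of the base, however degenerate its special fibers may be. In algebraic terms, *every nonsingular form of degree $d$ in more than $d^2$ variables over $\mathbb C((x,y))$ has a nontrivial zero* (Theorem 1.1). The bound is sharp. We also obtain an Oka principle for such families over Stein surfaces (Theorem 1.4).

We first recall the background. Gromov [G] proved the Oka principle for sections of submersions with dominating sprays, and Forstnerič [F1] showed that finitely many sprays which dominate together suffice. For smooth targets the scope of the principle is now much better understood. An, Du, Guo, Wang and Xie [ADG] characterized Oka manifolds by a local property and proved that all rationally connected projective manifolds are Oka. Rationally connected submersions over curves are treated in [DGX].

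Singular fibers present a different problem. The Oka principle for ramified maps [F2] *assumes* a holomorphic section near the singular fibers. Likewise, the principle over holomorphically convex manifolds, which is asked for in the appendix of [F1] and studied in [Pr], starts from a holomorphic section near the exceptional set. The existence of these initial sections is not a topological question. Over a curve, Lang's theorem [L] supplies them when $m\ge d$. Over a surface one expects the bound $m\ge d^2$, which holds for algebraic families by the Tsen–Lang theorem.

For analytic families this is the long-standing question whether $\mathbb C((x,y))$ is a $C_2$ field (see [COP]). The expected bound is known for diagonal forms, and hence for quadratic forms [CDLR]. Related results on Brauer groups and torsors are in [COP] and, for Stein surfaces, in [B]. To our knowledge the question has been open for nonsingular forms of every degree $d\ge3$. The obstacle is that a meromorphic section over a surface has points of indeterminacy. If one approximates the family by an algebraic one, the resulting sections may become more and more singular at these points, and neither Hensel's lemma nor Artin approximation applies uniformly.

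We overcome this with a correction theorem whose constant does not depend on the indeterminacy (Theorem 1.3). We resolve the indeterminacy, attach rational curves along curves meeting the exceptional set, and glue by sprays. The use of rational curves to remove obstructions comes from [KMM] and [GHS], and its use for uniform estimates appears in Gournay's Runge theorem [Go]. The gluing is a formal counterpart of that in [G] and [F1, section 4], and is related to the patching of [HH]. The curves are supplied by a theorem of Kollár [K1].

Two limitations should be stated. We do not treat forms with identically vanishing discriminant, so the full $C_2$ property is not proved. Also, for $d\ge4$ the global part of Theorem 1.4 has a subellipticity hypothesis which we do not verify.

## 1. The results.

All rings contain $\mathbb Q$. We consider forms $F(z_0,\dots,z_m)$ of degree $d\ge2$, and write $\nabla F=(\partial_0F,\dots,\partial_mF)$.

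**Definition 1.** The **discriminant** $\Delta(F)$ is the resultant of $\partial_0F,\dots,\partial_mF$. A form over an integral domain is **nonsingular** if $\Delta(F)\neq0$, that is, if it defines a smooth hypersurface over the fraction field.

We shall use the basic property of resultants: for some $\rho=\rho(d,m)$,
$$\Delta(F)\,z_a^{\rho}\in(\partial_0F,\dots,\partial_mF),\qquad a=0,\dots,m. \tag{1.1}$$

A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables over it has a nontrivial zero. Algebraically closed fields are $C_0$. We write $k((x,y))$ for the fraction field of $k[[x,y]]$. The following is our main result.

**1.1 Theorem.** *Let $k$ be a $C_i$ field of characteristic zero and $K$ a finite extension of $k((x,y))$. Every nonsingular form of degree $d$ in more than $d^{i+2}$ variables over $K$ has a nontrivial zero.*

For $k=\mathbb C$ the bound is optimal. The nonsingular form $\sum_{0\le a,b<d}x^ay^bz_{ab}^d$ in $d^2$ variables has no nontrivial zero, since its nonzero terms have distinct values under the lexicographic valuation.

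If $F$ has holomorphic coefficients on a complex space $X$, a nonzero holomorphic solution of $F(z)=0$ defines a meromorphic section of the family $\{F=0\}\subset X\times\mathbb{CP}^m$.

**1.2 Corollary.** *Let $X$ be a normal complex surface and $q\in X$. If $m\ge d^2$, every nonsingular form over $\mathcal O_{X,q}$ has a nontrivial zero in $\mathcal O_{X,q}^{m+1}$. Hence, in the same range, families with smooth general fiber have meromorphic sections near any connected exceptional curve in a complex surface.*

Theorem 1.1 is a consequence of the following result, which holds in the whole Fano range $d\le m$.

**1.3 Theorem.** *Let $2\le d\le m$, and let $(R,\mathfrak m)$ be a complete normal local domain of dimension two. There is an integer $N=N(d,m,R)\ge3$ with the following property. Let $F$ be a form of degree $d$ over $R$, and let $\delta\in\mathfrak m$ be a nonzero multiple of $\Delta(F)$. If $z\in R^{m+1}\setminus\{0\}$ satisfies*
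$$F(z)\in\delta^N\,(z_0,\dots,z_m)^d, \tag{1.2}$$
*then $F$ has a zero $Z\in R^{m+1}\setminus\{0\}$. Moreover, one can arrange that $Z\equiv\lambda z \pmod{\delta^3}$ for some $\lambda\in R$ lying in no minimal prime of $\delta R$.*

The point is that $N$ is independent of $z$ and $\delta$, and that the ideal $(z_0,\dots,z_m)$ occurs in (1.2) only to its natural power $d$.

**1.4 Theorem.** *Let $X$ be a connected Stein manifold of dimension two and $F$ a nonsingular form over $\mathcal O(X)$, with $2\le d\le m$. Put $\Delta=\Delta(F)$, $\Sigma=\{\Delta=0\}$ and $N=N(d,m,\mathbb C[[x,y]])$. Suppose that the zeros of $z\in\mathcal O(X)^{m+1}$ on $\Sigma$ form a discrete set, and that $F(z)\in\Delta^N(z_0,\dots,z_m)^d$ at every point of $\Sigma$.*

*(a) The equation $F=0$ has a holomorphic solution with only isolated zeros in a neighborhood of $\Sigma$.*

*(b) If $m\ge5$ and the submersion*
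$$\mathcal C=\{(x,\zeta):\ x\notin\Sigma,\ \zeta\ne0,\ F(x,\zeta)=0\}\longrightarrow X\setminus\Sigma$$
*is subelliptic in the sense of [F1], then $F$ has a nontrivial zero in $\mathcal O(X)^{m+1}$.*

*(c) For $d=3$ and $m\ge5$ this submersion is always subelliptic.*

Thus, for cubic equations in at least six unknowns over a Stein surface, the only obstruction to global solvability lies in a fixed infinitesimal neighborhood of the discriminant curve.

**Outline of the paper.** In section 2 we construct rational curves and sprays with uniformly bounded denominators. In section 3 we use them to solve the linearized equation. Theorem 1.3 is proved in section 4, Theorem 1.1 and Corollary 1.2 in section 5, and Theorem 1.4 in section 6.

## 2. Polynomial curves and sprays.

In sections 2–4 we assume $2\le d\le m$. For a ring $A$ put $P_e(A)=A\tau+\dots+A\tau^e$.

**Definition 2.** Let $\delta\in A$, let $F$ be a form over $A$, and let $F(z)=0$. A **curve of class $M$ through $z$** is a polynomial $\varphi\in z+P_e(A)^{m+1}$, with $e\le M$ and $F(\varphi)=0$, for which there is an $A$-linear map $S\colon P_{de}(A)\to P_e(A)^{m+1}$ satisfying
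$$\nabla F(\varphi)\cdot S(q)=\delta^Mq,\qquad q\in P_{de}(A). \tag{2.1}$$
Such curves $\varphi_1,\dots,\varphi_m$, with $v_j=\varphi_j'(0)$, form a **dominating collection of class $M$** if there are linear forms $\ell_j$ on $A^{m+1}$ and a vector $h\in A^{m+1}$ such that
$$\delta^Mw=\sum_{j=1}^m\ell_j(w)\,v_j+(\nabla F(z)\cdot w)\,h,\qquad w\in A^{m+1}. \tag{2.2}$$

Note that $\nabla F(z)\cdot v_j=0$. These conditions amount to finitely many polynomial identities, so they are preserved by ring homomorphisms. They remain valid when $M$ is increased.

A field $\kappa$ is *large* if every irreducible $\kappa$-variety with a smooth $\kappa$-point has a Zariski dense set of $\kappa$-points. A field with a nontrivial Henselian valuation is large [Po]. We use Kollár's theorem [K1, Theorem 1.4], which holds over all large fields: *if $Y$ is a smooth projective geometrically rationally connected variety over a large field $\kappa$ of characteristic zero, then for each $y\in Y(\kappa)$ there is a $\kappa$-morphism $\varphi\colon\mathbb P^1\to Y$ with $\varphi(0)=y$ and $\varphi^*TY$ ample.* It applies to smooth hypersurfaces with $d\le m$, since Fano manifolds are rationally connected [K2, V.2].

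**2.1 Lemma.** *There is an integer $M=M(d,m)\ge1$ with the following property. Let $A$ be a Henselian valuation ring, $F$ a form over $A$, and $\delta$ a nonzero nonunit divisible by $\Delta(F)$. Through every zero $z\in A^{m+1}$ of $F$ having a unit coordinate there passes a dominating collection of class $M$.*

*Proof.* We first consider a nonsingular form $F$ over a large field $\kappa$, with a nontrivial zero $z$. Let $Y=\{F=0\}\subset\mathbb P^m$. A morphism $\mathbb P^1\to Y$ of degree $e$ taking $0$ to $[z]$ is represented by some $\varphi\in z+P_e(\kappa)^{m+1}$. The kernel $\mathcal K_\varphi$ of the surjection $\nabla F(\varphi)\colon\mathcal O(e)^{m+1}\to\mathcal O(de)$ fits into the Euler sequence
$$0\to\mathcal O\to\mathcal K_\varphi\to\varphi^*TY\to0 .$$
If $\varphi^*TY$ is ample, then $H^1(\mathcal K_\varphi(-1))=0$, and therefore
$$\nabla F(\varphi)\colon P_e(\kappa)^{m+1}\to P_{de}(\kappa)\quad\text{is surjective.} \tag{2.3}$$
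So the scheme $\{\psi\in z+P_e^{m+1}:F(\psi)=0\}$ is smooth at $\varphi$, with tangent space $H^0(\mathcal K_\varphi(-1))$. This space maps onto $H^0(\varphi^*TY(-1))$, which generates the fiber at $0$. Hence the map $\psi\mapsto\psi'(0)\bmod z$ to $T_{[z]}Y$ is a submersion at $\varphi$.

By Kollár's theorem and largeness, the derivatives of the $\kappa$-curves satisfying (2.3) span $T_{[z]}Y$. Replacing $\psi(\tau)$ by $(1+a\tau)^e\psi(\tau/(1+a\tau))$ preserves (2.3) and adds $eaz$ to $\psi'(0)$. Thus there are curves $\varphi_1,\dots,\varphi_m$ satisfying (2.3) whose derivatives form a basis of $\ker\nabla F(z)$.

Now suppose that the lemma is false. For each $n$ choose data $(A_n,F_n,\delta_n,z_n)$ admitting no dominating collection of class $n$, and let $(A,F,\delta,z)$ be their ultraproduct for a nonprincipal ultrafilter. Then $A$ is a Henselian valuation ring.

The ideal $\mathfrak p=\bigcap_n\delta^nA$ is prime, and $V=A[1/\delta]=A_{\mathfrak p}$. Both $V$ and $A/\mathfrak p$ are Henselian valuation rings [EP, section 4.1]. The image of $\delta$ in $A/\mathfrak p$ is a nonzero nonunit, so the residue field $\kappa$ of $V$ is large. Since $\Delta(F)$ is a unit in $V$, the first part of the proof applies over $\kappa$.

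By (2.3) and Hensel's lemma, the curves $\varphi_j$ lift to $V$. By Nakayama's lemma, the maps (2.3) are surjective over $V$, and the vectors $\varphi_j'(0)$ form a basis of the kernel of the surjection $\nabla F(z)\colon V^{m+1}\to V$. So (2.1) and (2.2) hold over $V$ with $1$ in place of $\delta^M$.

The substitution $\tau\mapsto\delta^a\tau$ preserves this conclusion, and for large $a$ it makes all coefficients of the curves lie in $A$. Multiplying the remaining data by a power of $\delta$, we get a dominating collection over $A$ of some finite class $M$. By Łoś's theorem, such a collection exists over $A_n$ for infinitely many $n$. This is a contradiction. ♠

A curve of class $M$ gives a spray tangent to the level sets of any nearby form.

**2.2 Lemma.** *Let $A$ be a $\delta$-adically complete domain, $\delta\ne0$, and let $\varphi$ be a curve of class $M$ through a zero $z$ of a form $F_0$. Let $b\ge2M+1$ and $F\equiv F_0\pmod{\delta^b}$. For $\zeta\in z+\delta^bA^{m+1}$ there are polynomials*
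$$\Phi(\zeta;\tau)=\zeta+\sum_{j=1}^M\Phi_j(\zeta)\tau^j$$
*with coefficients in $A^{m+1}$ such that:*

*(i) $F(\Phi(\zeta;\tau))=F(\zeta)$ identically in $\tau$;*

*(ii) $\Phi(\zeta;\tau)\equiv\varphi(\tau)\pmod{\delta^{b-M}}$;*

*(iii) if $\zeta\equiv\zeta'\pmod{\delta^l}$ with $l\ge b$, then $\Phi(\zeta;\tau)\equiv\Phi(\zeta';\tau)\pmod{\delta^{l-M}}$.*

*Proof.* Write $\zeta=z+\delta^b\eta$ and look for $\Phi=\varphi+\delta^b\eta+\delta^{b-M}S(r)$ with $r\in P_{de}(A)$. The polynomial $F(\Phi)-F(\zeta)$ lies in $P_{de}(A)$. By Taylor's formula and (2.1) it equals
$$\delta^b\bigl(r+Q_1(\eta)+\delta^{b-2M}Q_2(\eta,r)\bigr),$$
where $Q_1,Q_2$ are polynomial maps over $A$ with values in $P_{de}(A)$. Since $b>2M$, the contraction principle gives a unique $r(\eta)$ for which this expression vanishes. The congruence $\eta\equiv\eta'\pmod{\delta^n}$ implies $r(\eta)\equiv r(\eta')\pmod{\delta^n}$. All three assertions follow. ♠

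## 3. The linear problem.

Let $R,F,\delta,z$ be as in Theorem 1.3, with $N\ge3$ to be specified in (4.1). By (1.2) there is a form $G$ of degree $d$ over $R$ such that $F(z)=\delta^NG(z)$. Put $F_0=F-\delta^NG$, so that $F_0(z)=0$. Since $\delta^N\in\Delta(F)\mathfrak m$, the discriminants of $F_0$ and $F$ differ by a unit factor. Hence $\Delta(F_0)$ divides $\delta$.

Choose a projective resolution $\widetilde X\to\operatorname{Spec}R$ on which the ideal sheaf $L=(z_0,\dots,z_m)\mathcal O_{\widetilde X}$ is invertible. After one more blowup if necessary, the closed fiber is a curve $E$. We regard $z$ as a nowhere vanishing section of $L^{\oplus(m+1)}$. Cohomology will be taken on $\widetilde X$.

The $R$-module $H^1(\mathcal O)$ has finite length $M_0$, independent of the resolution (see [Li]). The sheaf $L$ is globally generated, and $H^2$ of every coherent sheaf vanishes because the fibers have dimension at most one. So $H^1(L)$ is a quotient of a sum of copies of $H^1(\mathcal O)$, and
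$$\delta^{M_0}H^1(L)=0. \tag{3.1}$$

For a closed point $p\in E$ let $A_p$ be the completed local ring of $\widetilde X$ at $p$.

**3.1 Lemma.** *For all closed points $p\in E$ outside a finite set $S_0$ there is, in a suitable trivialization of $L$, a dominating collection of class $M$ for $F_0$ through $z$ over $A_p$. Here $M$ is the constant of Lemma 2.1.*

*Proof.* Let $\xi$ be the generic point of a component of $E$, and trivialize $L$ near $\xi$. Since $\delta\in\mathfrak m$, it vanishes at $\xi$. So Lemma 2.1 applies to the Henselization of $\mathcal O_{\widetilde X,\xi}$.

The resulting finitely many identities hold on an étale neighborhood $(U,\xi')$ of $\xi$ with the same residue field at $\xi'$. The closure of $\xi'$ maps birationally to the given component. Thus almost every closed point $p$ of that component has a preimage $p'\in U$ with the same residue field, and then $\widehat{\mathcal O}_{U,p'}=A_p$. ♠

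Fix these trivializations and collections. Enlarge $S_0$ so that it meets every component of $E$ and contains all points where $E$ meets a nonexceptional component of $\{\delta=0\}$.

**Definition 3.** A **tooth** $t$ consists of a closed point $p\in E\setminus S_0$, an effective Cartier divisor $D_t$ on $\widetilde X$ with $D_t\cap E=\{p\}$, and one curve $\varphi$ from the collection at $p$. We denote by $s$ a local equation of $D_t$ at $p$ and put $v=\varphi'(0)$.

The divisor $D_t$ is finite over $R$, and $\delta$ vanishes on none of its components. Teeth at distinct points have disjoint divisors. Let $D$ be the sum of the divisors of finitely many teeth at distinct points. As $R$ is complete, (3.1) shows that for each $e\ge1$:

$$\text{the cokernel of}\quad H^0(L(eD))\to\bigoplus_p s^{-e}A_p/A_p\quad\text{is annihilated by }\delta^{M_0}. \tag{3.2}$$

Put $M_1=M+M_0+1$.

**3.2 Proposition.** *There are teeth $t_1,\dots,t_r$ at distinct points $p_1,\dots,p_r$, with total divisor $D$, having the following property. For every $g\in H^0(L^d)$ there are $w\in H^0(L(D))^{m+1}$ and $c_i\in A_{p_i}$ such that*
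$$\nabla F_0(z)\cdot w=\delta^{M_1}g,\qquad w-c_iv_i/s_i\in A_{p_i}^{m+1}\quad(i=1,\dots,r).$$

*Proof.* For a tooth $t$ at $p$, let $Q_t$ consist of the sections $\nabla F_0(z)\cdot w$, where $w\in H^0(L(D_t))^{m+1}$ and $w-cv/s\in A_p^{m+1}$ for some $c\in A_p$. Since $\nabla F_0(z)\cdot v=0$, these sections have no poles. So $Q_t$ is a submodule of the finite $R$-module $H^0(L^d)$.

We claim that for every finite set $S\supset S_0$ of closed points,
$$\delta^{M_1}H^0(L^d)\subset\sum_{t\text{ at a point outside }S}Q_t. \tag{3.3}$$

Let $\mathcal K$ and $\mathcal I$ be the kernel and image of the sheaf map $\nabla F_0(z)\colon L^{\oplus(m+1)}\to L^d$. By (1.1), $\delta L^d\subset\mathcal I$. By Serre vanishing and prime avoidance there is an ample effective Cartier divisor $D'$ which misses $S$ and satisfies $H^1(\mathcal K(D'))=0$. It contains no component of $E$, so it is finite over $R$. As $R$ is complete, $D'$ is a disjoint union of divisors $D_p$, each meeting $E$ at a single point $p$.

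Given $g\in H^0(L^d)$, the vanishing provides $w\in H^0(L(D'))^{m+1}$ with $\nabla F_0(z)\cdot w=\delta g$. At each $p\in D'\cap E$, apply (2.2) to $sw$. This gives
$$\delta^Mw-\sum_{j=1}^m\ell_j(sw)\,v_j/s=\delta g\,h\in A_p^{m+1}.$$
By (3.2) there are sections $w_{p,j}\in H^0(L(D_p))^{m+1}$ with polar parts $\delta^{M_0}\ell_j(sw)v_j/s$. The section $\delta^{M+M_0}w-\sum_{p,j}w_{p,j}$ has no poles, and we add it to one of the $w_{p,j}$. Then
$$\delta^{M_1}g=\sum_{p,j}\nabla F_0(z)\cdot w_{p,j},$$
which proves (3.3).

This sum may use several teeth at the same point. To avoid that, choose, among all finite families of teeth at distinct points, one for which $Q=\sum Q_{t_i}$ is maximal. This is possible since $H^0(L^d)$ is Noetherian. By maximality, $Q_t\subset Q$ for every tooth $t$ at a point outside $S=S_0\cup\{p_1,\dots,p_r\}$. Hence (3.3) gives $\delta^{M_1}H^0(L^d)\subset Q$, which is the assertion. ♠

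The number of teeth depends on $z$. It will not enter any estimate.

## 4. Proof of Theorem 1.3.

We keep the notation of section 3 and set
$$b=M_1+M+M_0+1,\qquad N=b+M_1. \tag{4.1}$$
These numbers depend only on $d$, $m$ and $R$. Fix teeth as in Proposition 3.2, and write
$$A_i=A_{p_i},\qquad H=H^0(L(MD))^{m+1},\qquad H_i=s_i^{-M}A_i^{m+1}.$$
All these modules are $\delta$-adically complete.

Let $\Phi^i$ be the spray which Lemma 2.2 associates to the $i$-th tooth and the form $F$. For $\zeta\in z+\delta^bA_i^{m+1}$ and $c\in\delta^bA_i$ put
$$\Psi_i(\zeta,c)=\Phi^i(\zeta;c/s_i)\in H_i .$$
By Lemma 2.2 (i),
$$F(\Psi_i(\zeta,c))=F(\zeta)\in A_i. \tag{4.2}$$
If $\zeta'-\zeta$ and $c'-c$ are divisible by $\delta^l$, with $l\ge b$, then
$$\Psi_i(\zeta',c')-\Psi_i(\zeta,c)-(\zeta'-\zeta)-(c'-c)\,v_i/s_i\in\delta^{\,l+b-M}H_i. \tag{4.3}$$
Indeed, the coefficient of $1/s_i$ on the left is
$$\bigl(\Phi^i_1(\zeta')-v_i\bigr)(c'-c)+\bigl(\Phi^i_1(\zeta')-\Phi^i_1(\zeta)\bigr)c,$$
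which is divisible by $\delta^{l+b-M}$ by Lemma 2.2 (ii) and (iii). For $j\ge2$, the coefficient $\Phi^i_j(\zeta')c'^j-\Phi^i_j(\zeta)c^j$ is divisible by $\delta^{l+b}$.

A *configuration* is a collection $(Z,\zeta_i,c_i)$ with
$$Z\in z+\delta^bH,\qquad\zeta_i\in z+\delta^bA_i^{m+1},\qquad c_i\in\delta^bA_i .$$
Its *defects* are the elements $\epsilon_i=Z-\Psi_i(\zeta_i,c_i)\in H_i$. We call it *matched* if all defects vanish. In that case (4.2) shows that $F(Z)$ has no poles along $D$, so $F(Z)\in H^0(L^d)$.

As in the usual Oka principle, the proof alternates between a gluing step and an approximation step.

**4.1 Lemma (gluing).** *Suppose that $\epsilon_i\in\delta^lH_i$ for all $i$, where $l\ge b+M_0$. Then the configuration can be made matched by changing $Z$ and the $\zeta_i$ by multiples of $\delta^{l-M_0}$.*

*Proof.* By (3.2) there is $u\in\delta^{l-M_0}H$ such that $\eta_i=u+\epsilon_i\in\delta^{l-M_0}A_i^{m+1}$ for all $i$. Replace $Z$ by $Z+u$ and $\zeta_i$ by $\zeta_i+\eta_i$. By (4.3) the new defects lie in
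$$\delta^{\,l-M_0+b-M}H_i\subset\delta^{l+1}H_i.$$
Repeat this step and pass to the limit. ♠

**4.2 Lemma (approximation).** *Let $(Z,\zeta_i,c_i)$ be matched, with $F(Z)\in\delta^nH^0(L^d)$ and $n\ge N$. Then there is a matched configuration $(Z',\zeta_i',c_i')$ such that*
$$Z'-Z\in\delta^{n-M_1}H,\qquad F(Z')\in\delta^{n+1}H^0(L^d).$$

*Proof.* Put $l=n-M_1\ge b$. By Proposition 3.2 there are $w\in\delta^lH^0(L(D))^{m+1}$ and $a_i\in\delta^lA_i$ such that
$$\nabla F_0(z)\cdot w=-F(Z),\qquad\eta_i:=w-a_iv_i/s_i\in\delta^lA_i^{m+1}.$$
By (4.3), the configuration $(Z+w,\zeta_i+\eta_i,c_i+a_i)$ has defects divisible by $\delta^{l+b-M}=\delta^{n+1+M_0}$. Lemma 4.1 turns it into a matched configuration with $Z'=Z+w+u$, where $u\in\delta^{n+1}H$.

We compute in $H^0(L^d(dMD))$. The difference $\nabla F(Z)-\nabla F_0(z)$ is divisible by $\delta^b$, and
$$2l\ge l+b\ge n+1.$$
Taylor's formula therefore gives
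$$F(Z')\equiv F(Z)+\nabla F_0(z)\cdot w=0\pmod{\delta^{n+1}}.$$
So $\delta^{-n-1}F(Z')$ is a section of $L^d(dMD)$. It has no poles along $D$, because $F(Z')$ has none and $\delta$ is a unit at the generic points of $D$. Hence it is a section of $L^d$. ♠

We now finish the proof. The configuration $(z,z,0)$ is matched, and $F(z)=\delta^NG(z)\in\delta^NH^0(L^d)$. Applying Lemma 4.2 repeatedly, we obtain in the limit $Z\in z+\delta^bH$ with $F(Z)=0$. At the generic points of $E$ the function $\delta$ vanishes, the section $z$ does not, and the elements of $H$ are regular. Thus $Z\ne0$.

The components of $D$ map to height one primes of $R$ which do not contain $\delta$. By prime avoidance we can choose $\lambda\in R$ vanishing to high order at these primes and lying in no minimal prime of $\delta R$. Since $L\subset\mathcal O_{\widetilde X}$ and $R$ is normal, $\lambda H\subset R^{m+1}$. So $\lambda Z$ is a nontrivial zero of $F$ in $R^{m+1}$, and $\lambda Z\equiv\lambda z\pmod{\delta^b}$ with $b\ge3$. ♠

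## 5. Proof of Theorem 1.1.

Let $R_0=k[[x,y]]$, and let $R$ be its integral closure in $K$. This is a complete normal local domain of dimension two. The form $F$ has $m+1>d^{i+2}$ variables, so $d\le m$. Let $N=N(d,m,R)$.

Choose a primitive element $\theta\in R$ for $K/k((x,y))$, with minimal polynomial $P\in R_0[T]$. After clearing denominators we may write $F=\sum_j\theta^jF_j$, where the $F_j$ are forms over $R_0$. Let $\delta\in R_0$ be $x$ times the norm of $\Delta(F)P'(\theta)$. It is a nonzero nonunit, divisible in $R$ by both $\Delta(F)$ and $P'(\theta)$.

After a linear change of $x,y$ we may assume $\delta(0,y)\ne0$. By Weierstrass division there are a monic polynomial $\widetilde P$ and forms $\widetilde F_j$, all with coefficients in $k[[x]][y]$, such that
$$\widetilde P\equiv P,\qquad\widetilde F_j\equiv F_j\pmod{\delta^{N+2}}.$$

The element $a=\widetilde P'(\theta)$ is a unit multiple of $P'(\theta)$, so it divides $\delta$. Hence $\widetilde P(\theta)=a^2\delta^Nc$ for some $c\in R$. The equation $\widetilde P(\theta+a\delta^Nw)=0$ takes the form
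$$c+w+\delta^Nw^2Q(w)=0,\qquad Q\in R[w],$$
and is solved by the contraction principle. We obtain a root $\widetilde\theta\in R$ of $\widetilde P$ with $\widetilde\theta\equiv\theta\pmod{\delta^N}$.

The form $\widetilde F=\sum_j\widetilde\theta^{\,j}\widetilde F_j$ is congruent to $F$ modulo $\delta^N$. Its coefficients lie in the subfield
$$K_1=k((x))(y)(\widetilde\theta)\subset K,$$
which has transcendence degree one over $k((x))$. By Greenberg's theorem [Gb], $k((x))$ is $C_{i+1}$. By the theorem of Lang and Nagata [L, N], $K_1$ is then $C_{i+2}$.

Therefore $\widetilde F$ has a nontrivial zero $z$, which we may take in $R^{m+1}$. It satisfies
$$F(z)=(F-\widetilde F)(z)\in\delta^N(z_0,\dots,z_m)^d,$$
and Theorem 1.3 gives a nontrivial zero of $F$. ♠

*Proof of Corollary 1.2.* The completion of $\mathcal O_{X,q}$ is a normal domain, finite over a ring $\mathbb C[[x,y]]$. Theorem 1.1 gives a nonzero formal solution, and Artin's theorem [A] gives a nonzero convergent one. For the last assertion, contract the exceptional curve to a normal point. ♠

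## 6. The Oka principle over Stein surfaces.

*Proof of Theorem 1.4 (a).* Let $T\subset\Sigma$ be the discrete set of zeros of $z$ on $\Sigma$. For $q\in T$, apply Theorem 1.3 to $\widehat{\mathcal O}_{X,q}$ with $\delta=\Delta$. The greatest common divisor of the coordinates of the resulting solution is prime to $\Delta$. Dividing by it, we get a formal vector $Z_q$ with
$$F(Z_q)=0,\qquad Z_q\wedge z\equiv0\pmod{\Delta^3},$$
whose coordinates generate an ideal containing a power of $\mathfrak m_q$. By [A] we may take $Z_q$ convergent.

Let $\Sigma_3$ be the complex subspace defined by $\Delta^3$. On a punctured neighborhood of $q$ in $\Sigma_3$, the vectors $Z_q$ and $z$ differ by a unit factor. So the sheaves generated by $z$ off $T$ and by $Z_q$ near $q$ patch to an invertible sheaf on $\Sigma_3$. This sheaf is trivial, since $\Sigma_3$ is Stein of dimension one.

By Cartan's Theorem B, a generator lifts to a vector $Z\in\mathcal O(X)^{m+1}$. Near $q\in T$ we have $Z=u_qZ_q+\Delta^3Y_q$ with $u_q$ a unit. Adding a global multiple of $\Delta^3$ to $Z$, we can make each $Y_q$ vanish at $q$ to any prescribed order.

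Let $J$ be the ideal sheaf generated by the components of $\eta=\nabla F(Z)$. We claim that $F(Z)\in\Delta J^2$ at each point of $\Sigma$.

- Off $T$ we have $Z\ne0$, so $\Delta\in J$ by (1.1), while $F(Z)\in(\Delta^3)$.
- At $q\in T$, once $Y_q$ vanishes to high order, $Z$ and $Z_q$ generate the same ideal. By (1.1), $J$ then contains $\Delta\mathfrak m_q^n$ for some $n$ depending only on $Z_q$. If $Y_q$ vanishes to order at least $2n$, then $F(Z)\in\Delta^3\mathfrak m_q^{2n}\subset\Delta J^2$.

On a Stein neighborhood of $\Sigma$ [S] we can therefore write $F(Z)=\Delta\,\eta^ta\,\eta$ with a holomorphic matrix $a$. We finish by Tougeron's argument [T]. For a matrix $A$, Taylor's formula gives
$$F(Z+A\eta)=\eta^t\bigl(\Delta a+A+A^tQ(x,A)A\bigr)\eta$$
with $Q$ holomorphic. By the implicit function theorem, the middle factor vanishes for a unique small holomorphic matrix $A(x)$ near $\Sigma$, and $A=0$ on $\Sigma$.

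Then $Z'=Z+A\eta$ solves $F=0$. By Nakayama's lemma it generates the same ideal as $Z$ at the points of $\Sigma$. After shrinking the neighborhood, all its zeros lie in $T$. ♠

*Proof of Theorem 1.4 (b).* We use the Oka principle for ramified maps ([F2]; for the subelliptic case see the discussion after Theorem 1.1 in [F1]):

*Let $W\to X$ be a holomorphic map of a reduced complex space onto a Stein manifold which is a subelliptic submersion over the complement of a closed subvariety $\Sigma$. Then every continuous section which is holomorphic near $\Sigma$ is homotopic to a holomorphic section.*

By Cartan's theorems there are $f_1,f_2,f_3\in\mathcal O(X)$, with no common zero outside $T$, whose germs at the points of $T$ lie in the ideal generated by $Z'$. Set
$$W=\{(x,\zeta,w_1,w_2,w_3)\in X\times(\mathbb C^{m+1})^4:\ F(x,\zeta)=0,\ \ \zeta\cdot w_j=f_j(x),\ j=1,2,3\}.$$
By Theorem B, $Z'$ lifts to a holomorphic section of $W$ near $\Sigma$.

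Over $X\setminus\Sigma$ the space $W$ is an affine bundle over $\mathcal C$. It is thus a topological fiber bundle over $X\setminus\Sigma$ whose fiber is homotopy equivalent to the link of an isolated hypersurface singularity in $\mathbb C^{m+1}$. This link is $(m-2)$-connected [M]. Since $m\ge5$ and $\dim_{\mathbb R}X=4$, our section extends continuously to $X$ from a smaller neighborhood of $\Sigma$.

It remains to check that $W$ is subelliptic over $X\setminus\Sigma$. Let $U\subset X\setminus\Sigma$ be a small ball and $\sigma$ a fiber spray on $\mathcal C|_U$. Pull its vector bundle back to the Stein manifold $W|_U$. On the Stein total space of the pulled back bundle, Theorem B solves the linear equations $\sigma\cdot w_j=f_j$ with the given values of $w_j$ on the zero section. So $\sigma$ lifts to a spray on $W|_U$. The remaining vertical directions are spanned by the sprays
$$w_j\mapsto w_j+t(\zeta_ae_b-\zeta_be_a),$$
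where $e_0,\dots,e_m$ is the standard basis.

The Oka principle now gives a holomorphic section of $W$. Its component $\zeta$ is a zero of $F$, and $\zeta\neq0$ outside $T$. ♠

*Proof of Theorem 1.4 (c).* We carry out, with parameters, the construction of Kaliman and Zaidenberg [KZ]. Let $B$ be the symmetric trilinear form of $F$. For zeros $u,\zeta$ of $F$ put
$$\iota_u(\zeta)=B(u,u,\zeta)\,\zeta-B(u,\zeta,\zeta)\,u .$$
This is again a zero of $F$, representing the third point on the line through $[u]$ and $[\zeta]$. A direct computation gives
$$\iota_u(\iota_u(\zeta))=B(u,u,\zeta)^3\zeta.$$

Fix $(x_0,\zeta_0)\in\mathcal C$, and let $Y$ be the smooth cubic over $x_0$. Choose a general point $[\zeta']\in Y$. The line through $[\zeta_0]$ and $[\zeta']$ meets $Y$ in three distinct points; call the third one $[u_0]$. The set
$$\Lambda=\{[u]\in Y:\iota_u(\zeta')=0\}$$
is the union of the lines in $Y$ through $[\zeta']$. Lines through a general point are free, so $\Lambda$ has codimension at least two in $Y$. It does not contain $[u_0]$.

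A general very free rational curve through $[u_0]$ misses $\Lambda$ [K2, II.3.7], and the tangent vectors of such curves span $T_{[u_0]}Y$. By (2.3), each such curve extends to a holomorphic family $u(x,t)$ of polynomial curves, for $x$ near $x_0$. Put
$$\alpha=B(u(x,0),u(x,0),\zeta),\qquad\psi(x,\zeta,t)=\iota_{u(x,t)}\bigl(\iota_{u(x,0)}(\zeta)\bigr).$$
At $(x_0,\zeta_0)$ we have $\alpha\ne0$, and the components of $\psi$, homogenized in $t$, have no common zero on $\mathbb P^1$. Let $r(x,\zeta)$ be the resultant of two general linear combinations of these components, so that $r(x_0,\zeta_0)\neq0$. With $g=\alpha^4r$, define
$$\sigma(x,\zeta,t)=\alpha^{-3}\psi(x,\zeta,gt).$$
This map is holomorphic, equals $\zeta$ when $t=0$ or $g=0$, and never vanishes on $\mathcal C$. It is therefore a fiber spray on $\mathcal C$ over a neighborhood of $x_0$.

The birational involution $[u]\mapsto[\iota_u(\zeta')]$ is biregular at $[u_0]$. Hence finitely many of these sprays, together with $\zeta\mapsto e^t\zeta$, dominate at $(x_0,\zeta_0)$. Their derivatives at $t=0$ are homogeneous in $\zeta$, so they dominate over a neighborhood of $(x_0,[\zeta_0])$ in the projective family. By compactness of $Y$, finitely many such collections dominate over a neighborhood of $x_0$. ♠

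## References.

[A] M. Artin: On the solutions of analytic equations. Invent. Math. **5** (1968), 277–291.

[ADG] S. An, Y.-H. Du, B. Guo, P.-C. Wang, S.-Y. Xie: Local characterizations of Oka manifolds. arXiv:2610.10475.

[B] O. Benoist: On the field of meromorphic functions on a Stein surface. Preprint.

[CDLR] M. D. Choi, Z. D. Dai, T. Y. Lam, B. Reznick: The Pythagoras number of some affine algebras and local algebras. J. Reine Angew. Math. **336** (1982), 45–82.

[COP] J.-L. Colliot-Thélène, M. Ojanguren, R. Parimala: Quadratic forms over fraction fields of two-dimensional Henselian rings and Brauer groups of related schemes. In: Algebra, Arithmetic and Geometry (Mumbai, 2000), Tata Institute, 2002, 185–217.

[DGX] Y.-H. Du, B. Guo, S.-Y. Xie: Algebraic approximation and Oka maps for rationally connected fibrations. arXiv:2609.11883.

[EP] A. J. Engler, A. Prestel: *Valued Fields.* Springer, 2005.

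[F1] F. Forstnerič: The Oka principle for sections of subelliptic submersions. Math. Z. **241** (2002), 527–551.

[F2] F. Forstnerič: The Oka principle for multivalued sections of ramified mappings. Forum Math. **15** (2003), 309–328.

[G] M. Gromov: Oka's principle for holomorphic sections of elliptic bundles. J. Amer. Math. Soc. **2** (1989), 851–897.

[Gb] M. J. Greenberg: Rational points in Henselian discrete valuation rings. Publ. Math. IHÉS **31** (1966), 59–64.

[GHS] T. Graber, J. Harris, J. Starr: Families of rationally connected varieties. J. Amer. Math. Soc. **16** (2003), 57–67.

[Go] A. Gournay: A Runge approximation theorem for pseudo-holomorphic maps. Geom. Funct. Anal. **22** (2012), 311–351.

[HH] D. Harbater, J. Hartmann: Patching over fields. Israel J. Math. **176** (2010), 61–107.

[K1] J. Kollár: Rationally connected varieties over local fields. Ann. of Math. **150** (1999), 357–367.

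[K2] J. Kollár: *Rational Curves on Algebraic Varieties.* Springer, 1996.

[KMM] J. Kollár, Y. Miyaoka, S. Mori: Rationally connected varieties. J. Algebraic Geom. **1** (1992), 429–448.

[KZ] S. Kaliman, M. Zaidenberg: Algebraic Gromov's ellipticity of cubic hypersurfaces. Proc. Steklov Inst. Math. (2025).

[L] S. Lang: On quasi algebraic closure. Ann. of Math. **55** (1952), 373–390.

[Li] J. Lipman: Rational singularities, with applications to algebraic surfaces and unique factorization. Publ. Math. IHÉS **36** (1969), 195–279.

[M] J. Milnor: *Singular Points of Complex Hypersurfaces.* Princeton University Press, 1968.

[N] M. Nagata: Note on a paper of Lang concerning quasi algebraic closure. Mem. Coll. Sci. Univ. Kyoto **30** (1957), 237–241.

[Po] F. Pop: Embedding problems over large fields. Ann. of Math. **144** (1996), 1–34.

[Pr] J. Prezelj: A relative Oka–Grauert principle for holomorphic submersions over 1-convex spaces. Trans. Amer. Math. Soc. **362** (2010), 4213–4228.

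[S] Y.-T. Siu: Every Stein subvariety admits a Stein neighborhood. Invent. Math. **38** (1976), 89–100.

[T] J.-C. Tougeron: *Idéaux de fonctions différentiables.* Springer, 1972.
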